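# Dar's conjecture up to a universal constant, and the optimal dimension dependence in the stability of the Brunn–Minkowski and Prékopa–Leindler inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dar conjectured a strengthening of the Brunn–Minkowski inequality in terms of the largest overlap of two convex bodies. We prove it in every dimension, up to a universal constant in the improvement term. This settles the conjecture that the optimal constant in the quantitative Brunn–Minkowski inequality for convex bodies has order $n^{-2}$; the best previous order was $n^{-5}$. For log-concave functions we obtain the optimal order $n^{-1}$ in the quantitative Prékopa–Leindler inequality and in the Minkowski inequality of Colesanti and Fragalà.

## 1. Introduction

For log-concave probability densities $f,g$ on $\mathbb R^n$, let $\delta J(f,g)$ be the right derivative at $t=0$ of $\int\sup_{x+ty=z}f(x)g(y)^t\,dz$. Colesanti and Fragalà [CF] proved that
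$$\delta J(f,g)\ge n+\int f\log f ,$$
with equality only for translates. This equality case gives uniqueness in their Minkowski problem. It comes from the equality case of the Prékopa–Leindler inequality, the functional form of the Brunn–Minkowski inequality. We determine how stable these equality cases are in high dimension.

### Previous results

For convex bodies $K,L\subset\mathbb R^n$ put
$$k=|K|^{1/n},\qquad l=|L|^{1/n},\qquad m=\max_x|K\cap(L+x)|^{1/n},$$
and assume $k\le l$. Dar [Da] conjectured in 1999 that
$$|K+L|^{1/n}\ \ge\ m+\frac{kl}{m}\ =\ k+l+\frac{(k-m)(l-m)}{m}.\tag{1}$$
Xi and Leng [XL] proved this in the plane. For $n\ge3$ it is known only in special cases (see [Bö]).

Let $\alpha(K,L)=\min_x|k^{-1}K\,\triangle\,(l^{-1}L+x)|$. Figalli, Maggi and Pratelli [FMP] proved
$$|K+L|^{1/n}\ge(k+l)\Big(1+\gamma_n\,\frac kl\,\alpha(K,L)^2\Big)\tag{2}$$
with $\gamma_n$ of order $n^{-14}$. Segal [Se] improved this to $n^{-7}$, and Kolesnikov and Milman [KM] to $n^{-5.5}$. Their estimate becomes $n^{-5}$ with the recent solution of the Kannan–Lovász–Simonovits conjecture [KLS]. Segal observed that (1) would give $n^{-2}$. Harutyunyan [Ha] showed that no larger order is possible, and conjectured that $n^{-2}$ is the truth.

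For the Prékopa–Leindler inequality, Böröczky and De [BD] proved stability for log-concave functions, with a superexponential constant and a non-optimal exponent. Figalli, van Hintum and Tiba [FHT] obtained the sharp exponent for general functions, without determining the dependence on $n$.

### New results

Throughout, $c_0=10^{-9}$. This value is not optimized.

**Theorem 1.** *For every $n$ and all convex bodies $K,L\subset\mathbb R^n$ with $k\le l$,*
$$|K+L|^{1/n}\ \ge\ k\Big(\frac mk\Big)^{c_0}+l\Big(\frac km\Big)^{c_0},\tag{3}$$
$$|K+L|^{1/n}\ \ge\ k+l+\frac{c_0^2}{4}\cdot\frac{(k-m)(l-m)}{m}.\tag{4}$$
*If $K$ and $L$ have the same centroid, then (3) also holds with $|K\cap L|^{1/n}$ in place of $m$.*

Dar's conjecture is (3) with exponent $1$. We do not prove that sharp form.

Theorem 1 is dimension-free. If $|K|=|L|=1$ and $|\frac{K+L}2|\le(1+\varepsilon)^n$, it gives an overlap of volume at least $e^{-Cn\sqrt\varepsilon}$, with $C$ universal. The earlier forms of (2) say nothing unless $\varepsilon\lesssim n^{-5}$.

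**Corollary 2.** *Inequality (2) holds with $\gamma_n=c_0^2/(8n^2)$, which proves Harutyunyan's conjecture. Moreover, the mixed volume $V_1(K,L)=V(K,\dots,K,L)$ of any two convex bodies satisfies*
$$V_1(K,L)\ge|K|^{\frac{n-1}n}|L|^{\frac1n}\Big(1+\frac{c_0^2}{4n^2}\,\alpha(K,L)^2\Big).$$

**Theorem 3.** *Let $f,g$ be log-concave probability densities on $\mathbb R^n$ with the same barycenter. If $h$ is measurable and $h(\frac{x+y}2)\ge\sqrt{f(x)g(y)}$ for all $x,y$, then*
$$\int h\ \ge\ \cosh^{n+1}\Big(\frac{c_0}{n+1}\log\int\min(f,g)\Big)\ \ge\ 1+\frac{c_0^2}{8(n+1)}\|f-g\|_1^2 .\tag{5}$$
*Furthermore,*
$$\delta J(f,g)\ \ge\ n+\int f\log f+\frac{c_0^2}{8(n+1)}\|f-g\|_1^2 .\tag{6}$$

The order $1/n$ is optimal in both inequalities, even if translations are allowed. Indeed, let $Q$ be the centered unit cube, $f=1_Q$ and $g=e^{-1}1_{e^{1/n}Q}$. Every translate of $g$ is at $L^1$ distance at least $1$ from $f$. The two deficits are $\cosh^n\frac1{2n}-1$ and $n(e^{1/n}-1)-1$, and both are $O(1/n)$.

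### Method

We take an almost worst pair of bodies in a large dimension and translate both bodies optimally. The second-order condition then relates four covariance matrices to a matrix $R$ defined by an integral over the boundary of $K\cap L$. A new dimension-free boundary inequality controls the spectrum of $R$. This lets us cut both bodies by a random hyperplane so that the pair stays almost as bad. The worst violation in dimension $n$ is therefore $o(n)$, and taking products shows that there is no violation.

The proof relies on two 2026 preprints, quoted below as Theorems A and B. It also uses Eldan's stochastic localization [El] and the principle behind the central limit theorem for convex sets [Kl]. Reducing a tensorizing inequality to Gaussian data is a classical idea; see [MNT] for a recent use with centered log-concave functions.

## 2. An entropic formulation

We write $\Sigma[v]=v\cdot\Sigma v$, and $\|\cdot\|$ for the Hilbert–Schmidt norm. Let $\mathcal K^n_o$ be the class of convex bodies with the origin in their interior. For $K\in\mathcal K_o^n$ define
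$$\mathcal E(K)=\min_{\ell\in\mathbb R^n}\log\int_Ke^{\ell\cdot x}\,dx .$$
The minimizer $\ell_K$ is unique. The probability measure $\mu_K$ with density $p_K=e^{\ell_K\cdot x-\mathcal E(K)}1_K$ has barycenter $0$ and entropy $\mathcal E(K)$. Let $\Sigma_K$ be its covariance matrix, and put $|\xi|_K=\Sigma_K[\xi]^{1/2}$. The following properties are elementary.

**(E1)** The functional $\mathcal E$ is increasing, additive under Cartesian products, and satisfies $\mathcal E(TK)=\mathcal E(K)+\log|\det T|$. Hence it is continuous on $\mathcal K_o^n$. Also $\mathcal E(K)\le\log|K|$, with equality if $K$ has centroid $0$.

**(E2)** The function $x\mapsto-\mathcal E(K-x)$ is the Legendre transform of $\ell\mapsto\log\int_Ke^{\ell\cdot u}du$. It tends to $+\infty$ at $\partial K$, and
$$\mathcal E(K-x)=\mathcal E(K)-\ell_K\cdot x-\tfrac12\Sigma_K^{-1}[x]+o(|x|^2).$$

All our results follow from the next theorem.

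**Theorem 4.** *Let $0<\lambda<\frac12$, $\kappa=c_0(1-2\lambda)$ and $H=-\lambda\log\lambda-(1-\lambda)\log(1-\lambda)$. For all $K,L\in\mathcal K_o^n$,*
$$\mathcal E(K+L)\ge nH+\lambda\mathcal E(K)+(1-\lambda)\mathcal E(L)+\kappa\big(\mathcal E(K)-\mathcal E(K\cap L)\big).$$

The first external input is the centered logarithmic Brunn–Minkowski inequality of Liu, Sun and Xiong. It builds on the proof of the symmetric case in [OA]. Here $h_K$ is the support function of $K$.

**Theorem A** ([LSX, §1]; also the limit $p\to0$ of Theorem 1.4 there). *For $K,L\in\mathcal K^n_o$, the body $W=\{x:\ x\cdot u\le\sqrt{h_K(u)h_L(u)}\text{ for all }u\}$ satisfies $\mathcal E(W)\ge\frac12(\mathcal E(K)+\mathcal E(L))$.*

**Theorem B** (Letwin [Le, Theorem 1.2]). *If $X$ is log-concave and isotropic (mean $0$, covariance $I$), then $\operatorname{Var}(B[X])\le8\|B\|^2$ for every symmetric matrix $B$.*

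By duality, Theorem B gives, for real or complex $\varphi$,
$$\|\mathbb E\,\varphi(X)(XX^T-I)\|^2\le8\,\mathbb E|\varphi(X)|^2 .\tag{7}$$
Taking $\varphi$ linear shows that the symmetric matrices $T_j=\mathbb E\,X_jXX^T$ satisfy
$$\textstyle\sum_jT_j^2\le8I.\tag{8}$$

We also use two standard facts [LV, CS].

**(L1)** A centered log-concave random variable of variance $s^2$ has density at most $1/s$, and is nonnegative with probability at least $1/e$.

**(L2)** Isotropic log-concave densities $q$ on $\mathbb R^2$ satisfy $c1_{\{|x|\le c\}}\le q(x)\le Ce^{-c|x|}$ with universal $c,C>0$. Every sequence of them has a subsequence that converges to another such density, pointwise off the boundary of the support of the limit.

## 3. A boundary inequality

In this section $P$ is a full-dimensional polytope with outer unit normal $\nu$. Boundary integrals are taken with respect to surface measure.

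**Lemma 5.** *Let $p=e^{-q}1_P$ be a probability density, with $q$ smooth and convex on $\mathbb R^n$. Let $\bar x$ be its barycenter and $A$ its covariance. Then for every $v\in\mathbb R^n$,*
$$\int_{\partial P}\frac{(v\cdot\nu)^2}{(x-\bar x)\cdot\nu}\,p\ \le\ A^{-1}[v].$$

*Proof.* Assume $\bar x=0$, and let $x\cdot\nu_i\le h_i$ be the facet inequalities of $P$. For large $N$ put
$$K=\{(x,y)\in P\times\mathbb R^N:\ |y|\le1-q(x)/N\}.$$
By symmetry in $y$, we have $\ell_K=(\ell_N,0)$ and $\Sigma_K$ is block diagonal. The $x$-marginal $p_N$ of $\mu_K$ is proportional to $(1-q/N)^Ne^{\ell_N\cdot x}$. Let $A_N$ be its covariance.

The vector $\ell_N$ minimizes $\int_P(1-q/N)^Ne^{\ell\cdot x}dx$. These convex functions of $\ell$ converge to a strictly convex function minimized at $0$. So $\ell_N\to0$, and $p_N\to p$ uniformly on $P$.

Apply Theorem A to the two bodies $K\pm t(v,0)$, with $t$ small. The resulting body $W$ is contained in
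$$K_t=\Big\{(x,y)\in K:\ x\cdot\nu_i\le h_i-\frac{t^2(v\cdot\nu_i)^2}{2h_i}\ \text{ for all }i\Big\}.$$
Using (E2), and $\ell_K$ as a competitor in the definition of $\mathcal E(K_t)$, we get
$$-\frac{t^2}2A_N^{-1}[v]+o(t^2)\le\mathcal E(K_t)-\mathcal E(K)\le\log\mu_K(K_t)=-\frac{t^2}2\int_{\partial P}\frac{(v\cdot\nu)^2}{x\cdot\nu}\,p_N+o(t^2).$$
Let $t\to0$ and then $N\to\infty$. ∎

We now pass from constant vector fields to linear ones, without losing a power of $n$.

**Proposition 6.** *Let $P\in\mathcal K_o^n$ be a polytope with $\Sigma_P=I$. For every $n\times n$ matrix $B$,*
$$\mathcal Q:=\int_{\partial P}\frac{(Bx\cdot\nu)^2}{x\cdot\nu}\,p_P\ \le\ C_1\|B\|^2,\qquad C_1=600 .$$

*Proof.* We run the localization process of [El]. Let $p_t$ be the probability density proportional to $e^{\ell_t\cdot x-Q_t[x]/2}p_P(x)$, with barycenter $\bar x_t$ and covariance $A_t$. Here $\ell_0=0$, $Q_0=0$, and for a standard Brownian motion $W_t$,
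$$d\ell_t=A_t^{-1/2}dW_t+A_t^{-1}\bar x_t\,dt,\qquad dQ_t=A_t^{-1}dt .$$
Let $T_j=T_j(t)$ be the matrices in (8) for the vector $A_t^{-1/2}(X-\bar x_t)$, where $X\sim p_t$. Itô's formula gives
$$dp_t(x)=p_t(x)\,(x-\bar x_t)\cdot A_t^{-1/2}dW_t,\qquad d\bar x_t=A_t^{1/2}dW_t,$$
$$dA_t=A_t^{1/2}\Big(\sum_jT_j\,dW_t^j-I\,dt\Big)A_t^{1/2},$$
$$dA_t^{-1}=A_t^{-1/2}\Big(-\sum_jT_j\,dW_t^j+\big(I+\sum_jT_j^2\big)dt\Big)A_t^{-1/2}.$$

*Martingales.* By (8), $e^{-9t}\operatorname{tr}A_t^{-1}$ is a nonnegative local supermartingale. Hence the coefficients of the equation stay bounded on bounded time intervals, and the process does not explode. Moreover $\mathbb E\operatorname{tr}A_\tau^{-1}\le ne^{9t}$ for all stopping times $\tau\le t$.

By (L1), applied to the marginal in the normal direction, the integral of $p_\tau$ over a facet is at most $(\operatorname{tr}A_\tau^{-1})^{1/2}$. So $\int_{\partial P}p_\tau$ is bounded in $L^2$, uniformly in $\tau\le t$.

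The processes $p_t(x)$ and $e^t(x-\bar x_t)p_t(x)$ have no drift. Their integrals over $\partial P$ against bounded functions are therefore true martingales. With $\theta(x)=(Bx\cdot\nu)/(x\cdot\nu)$, this gives
$$\mathbb E\int_{\partial P}\theta\,(B\bar x_t\cdot\nu)\,p_t=(1-e^{-t})\mathcal Q,\qquad\mathbb E\int_{\partial P}\theta^2\,\big((x-\bar x_t)\cdot\nu\big)\,p_t=e^{-t}\mathcal Q .$$
The Cauchy–Schwarz inequality and Lemma 5, applied to $p_t$ with $v=B\bar x_t$, yield
$$(1-e^{-t})^2\mathcal Q^2\le e^{-t}\mathcal Q\cdot\mathbb EA_t^{-1}[B\bar x_t].$$
Since $e^t(1-e^{-t})^2\ge t^2$, we obtain
$$\mathcal Q\le t^{-2}\,\mathbb EA_t^{-1}[B\bar x_t].\tag{9}$$

*Growth of the right side.* Put $v=A_t^{-1/2}B\bar x_t$ and $Z=A_t^{-1/2}BA_t^{1/2}$. Consider
$$V=|v|^2=A_t^{-1}[B\bar x_t],\qquad U=\|Z\|^2=\operatorname{tr}(A_t^{-1}BA_tB^T).$$
By Itô's formula and (8), the drift of $U$ is
$$\sum_j\|T_jZ\|^2-\sum_j\langle T_jZ,ZT_j\rangle\le16U .$$
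The drift of $V$ is
$$V+\sum_j|T_jv|^2+U-2\sum_jT_jv\cdot Ze_j\le17V+2U .$$
So $e^{-18t}(U+V)$ is a nonnegative local supermartingale starting at $\|B\|^2$. Taking $t=1/9$ in (9) gives $\mathcal Q\le81e^2\|B\|^2\le600\|B\|^2$. ∎

**Corollary 7.** *Let $P\in\mathcal K^n_o$ be any polytope, let $\Gamma$ be a union of its facets, and put $R=\int_\Gamma x\,\nu^T\,p_P$. The complex eigenvalues $\rho_1,\dots,\rho_n$ of $R$ satisfy*
$$\sum_j(\operatorname{Re}\rho_j)^2\le C_1\sum_j\operatorname{Re}\rho_j .\tag{10}$$

*Proof.* A linear change of variables replaces $R$ by a similar matrix, so we may assume $\Sigma_P=I$. By Cauchy–Schwarz and Proposition 6,
$$\|R\|^2=\int_\Gamma(R^Tx\cdot\nu)\,p_P\le\Big(\int_\Gamma(x\cdot\nu)\,p_P\Big)^{1/2}\sqrt{C_1}\,\|R\|=\sqrt{C_1\operatorname{tr}R}\;\|R\| .$$
Thus $\|R\|^2\le C_1\operatorname{tr}R$. Schur's inequality $\sum|\rho_j|^2\le\|R\|^2$ finishes the proof. ∎

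## 4. Random hyperplane sections

For $K\in\mathcal K_o^n$ with $n\ge2$, and $\xi\ne0$, define
$$e_K(\xi)=\mathcal E(K\cap\xi^\perp)-\mathcal E(K)+\log\frac{\sqrt{2\pi}\,|\xi|_K}{|\xi|},$$
where the first term is computed inside $\xi^\perp$. This quantity is unchanged by scaling $\xi$, and by the substitution $(K,\xi)\mapsto(TK,T^{-T}\xi)$.

**Lemma 8.** *(i) We have $|e_K(\xi)|\le C_2$ for a universal constant $C_2$.*

*(ii) For every $\varepsilon>0$ there is $\gamma>0$, independent of $n$ and $K$, with the following property. Let $\xi$ be a nonzero centered Gaussian vector such that the covariance $D$ of $\Sigma_K^{1/2}\xi$ satisfies $\|D\|_{\rm op}\le\gamma\operatorname{tr}D$. Then, with probability at least $0.9$,*
$$|e_K(\xi)|\le\varepsilon\qquad\text{and}\qquad\big|\log\big(|\xi|_K^2/\mathbb E|\xi|_K^2\big)\big|\le\varepsilon .$$

*Proof.* Assume that $X\sim\mu_K$ is isotropic. For a unit vector $\xi$,
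$$e_K(\xi)=\min_{\ell\perp\xi}\log\Big(\sqrt{2\pi}\int_{\xi^\perp}e^{\ell\cdot x}p_K\Big).$$
Write the minimizer as a multiple of a unit vector $v\perp\xi$. Let $q$ be the density of $(\xi\cdot X,v\cdot X)$, which is isotropic and log-concave. Then
$$e_K(\xi)=\min_{t\in\mathbb R}\log\Big(\sqrt{2\pi}\int e^{ts}q(0,s)\,ds\Big).\tag{11}$$
The bounds in (L2) give (i). They also show that the minimizing $t$ is bounded by a universal constant.

For (ii), normalize $\operatorname{tr}D=1$. Then $\mathbb E|\xi|^2=1$ and $\operatorname{Var}|\xi|^2\le2\gamma$, so $|\xi|\to1$ in probability as $\gamma\to0$. It remains to show that $e_K(\xi)\to0$ in probability, uniformly in $K$ and $D$.

For fixed $\omega\in\mathbb R$ put
$$\phi(\xi)=\mathbb E_Xe^{i\omega\xi\cdot X}-e^{-\omega^2/2},\qquad\Psi(\xi)=\mathbb E_X\big[Xe^{i\omega\xi\cdot X}\big]-i\omega e^{-\omega^2/2}\xi .$$
We claim that
$$\mathbb E_\xi|\phi|^2+\mathbb E_\xi|\Psi|^2\le C(\omega)\gamma.\tag{12}$$

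By Theorem B, $D[X]$ has mean $1$ and variance at most $8\gamma$. Hence $Y=e^{-\omega^2D[X]/2}-e^{-\omega^2/2}$ satisfies $\mathbb EY^2\le2\omega^4\gamma$. We have $\mathbb E_\xi\phi=\mathbb EY$ and $\mathbb E_\xi\Psi=\mathbb E\,XY$. By Bessel's inequality, both have squared norm at most $\mathbb EY^2$.

Since $|\nabla\phi|\le|\omega|$, the Gaussian Poincaré inequality gives $\operatorname{Var}\phi\le\omega^2\gamma$. The Jacobian of $\Psi$ is
$$\Psi'(\xi)=i\omega\Big(\mathbb E_X\,e^{i\omega\xi\cdot X}(XX^T-I)+\phi(\xi)I\Big).$$
So the Gaussian Poincaré inequality and (7) give
$$\mathbb E|\Psi-\mathbb E\Psi|^2\le\mathbb E\|\Psi'D^{1/2}\|^2\le2\omega^2\big(8\gamma+\mathbb E|\phi|^2\big).$$
This proves (12).

Suppose the uniform convergence fails. By (12) and a diagonal argument, there is then a sequence of bodies $K_j$ and vectors $\xi_j$ such that $e_{K_j}(\xi_j)$ stays away from $0$, while $|\xi_j|\to1$, $\phi(\xi_j)\to0$ and $|\Psi(\xi_j)|\to0$ for every rational $\omega$.

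Let $q_j$ be the densities in (11) for the unit vectors $\xi_j/|\xi_j|$. Pass to a limit $q$ as in (L2). Since $v_j\perp\xi_j$, a vector $(X_1,X_2)$ with density $q$ satisfies
$$\mathbb Ee^{i\omega X_1}=e^{-\omega^2/2},\qquad\mathbb EX_2e^{i\omega X_1}=0$$
for all $\omega$. Thus $X_1$ is standard Gaussian and $\mathbb E[X_2\mid X_1]=0$.

The origin is interior to the support of $q$, so the line $\{x_1=0\}$ meets the boundary of that support in at most two points. By dominated convergence, $\int q(x_1,s)ds$ and $\int s\,q(x_1,s)ds$ are continuous at $x_1=0$, and
$$\int q_j(0,s)\,ds\to\frac1{\sqrt{2\pi}},\qquad\int s\,q_j(0,s)\,ds\to0 .$$
In (11), use $t=0$ for an upper bound. For a lower bound use $e^{ts}\ge1+ts$ and the boundedness of the minimizing $t$. It follows that $e_{K_j}(\xi_j)\to0$, a contradiction. ∎

## 5. A scalar inequality

Fix $\lambda,\kappa,H$ as in Theorem 4. Put $a=\lambda+\kappa$ and $b=1-\lambda$, so that $a+b=1+\kappa\le2$. For positive numbers $x,y,z,w$ define
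$$G(x,y,z,w)=\log z+\kappa\log w-a\log x-b\log y-H .$$
This function is invariant under a common scaling of its arguments. Since $b-\kappa\ge\lambda$,
$$z\ge\frac{x+y}2\ \text{ and }\ w\ge\frac{\sqrt\kappa}2\min(x,y)\quad\Longrightarrow\quad G\ge\lambda\Big|\log\frac yx\Big|-C(\lambda).\tag{13}$$

**Lemma 9.** *For every $\varepsilon>0$ there is $\eta=\eta(\varepsilon,\lambda)\in(0,1]$ with the following property. Suppose that $-\eta\le\rho\le C_1+\eta$ and*
$$\frac{(s+t)^2}{z^2}+\kappa\frac{(s+\rho(t-s))^2}{w^2}\le(1+\eta)\Big(a\frac{s^2}{x^2}+b\frac{t^2}{y^2}\Big)\quad\text{for all }s,t\in\mathbb R.\tag{14}$$
*Then $G(x,y,z,w)\ge-\varepsilon$.*

*Proof.* Normalize $x=1$. The choices $(s,t)=(1,y)$ and $s=t=\min(1,y)$ give
$$z^2\ge\frac{(1+y)^2}{(1+\eta)(1+\kappa)},\qquad w^2\ge\frac{\kappa\min(1,y)^2}{(1+\eta)(1+\kappa)}.\tag{15}$$
If $G\le0$, then (13) and (15) confine $(y,z,w)$ to a compact subset of $(0,\infty)^3$ that depends only on $\lambda$. By compactness, it suffices to prove $G\ge0$ when $\eta=0$.

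Take $(s,t)=(1,y)$ in (14) and use $\log u\le u-1$. Whenever $1+\rho(y-1)>0$, this gives
$$G\ge\big[\log(1+y)-b\log y-H\big]+\kappa\log\big(1+\rho(y-1)\big).\tag{16}$$
The bracket is nonnegative by the weighted AM–GM inequality. Since $H\le\log2$, the bracket is also at least
$$\log\frac{1+y}{2\sqrt y}+\frac{1-2\lambda}2\log\frac1y .\tag{17}$$

If $y\ge1$, both terms in (16) are nonnegative.

If $1-\frac1{2C_1}\le y<1$, then $\log(1-\rho(1-y))\ge-2C_1\log\frac1y$. So (16) and (17) give $G\ge0$, because $4C_1c_0\le1$.

If $y<1-\frac1{2C_1}$, we use (15), (17) and $\kappa\le\frac{1-2\lambda}2$ to get
$$G\ge\log\frac{1+y}{2\sqrt y}-\frac{1+\kappa}2\log(1+\kappa)-\frac\kappa2\log\frac1\kappa .$$
The first term exceeds $8\cdot10^{-8}$. Since $\kappa\le10^{-9}$, the two subtracted terms total less than $2\cdot10^{-8}$. ∎

## 6. Proof of Theorem 4

Put
$$\Theta(K,L)=nH+a\,\mathcal E(K)+b\,\mathcal E(L)-\mathcal E(K+L)-\kappa\,\mathcal E(K\cap L),\qquad\theta_n=\sup_{K,L\in\mathcal K^n_o}\Theta(K,L).$$
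We must show that $\theta_n\le0$. Note that $\Theta$ is unchanged when one invertible linear map is applied to both bodies.

**Step 0: $\theta_n$ is finite.** By (L1), $K$ contains the ellipsoid $\{x:\Sigma_K^{-1}[x]\le e^{-2}\}$. Since Gaussians maximize entropy for a given covariance, $\mathcal E(K)\le\frac12\log\det(2\pi e\Sigma_K)$. The same holds for $L$.

Diagonalize $\Sigma_K$ and $\Sigma_L$ simultaneously. We then find centered coordinate boxes $K'\subset K$ and $L'\subset L$ with $\Theta(K,L)\le\Theta(K',L')+C(n)$. For such boxes, $\Theta$ is a sum of one-dimensional terms
$$H+\lambda\log s+(1-\lambda)\log t+\kappa\log_+(s/t)-\log(s+t),$$
where $s,t$ are side lengths. Each term is at most $0$, by AM–GM and $\kappa\le1-2\lambda$.

Taking Cartesian powers gives $\theta_{Nn}\ge N\theta_n$. So it suffices to prove that, for each $\varepsilon>0$,
$$\theta_n\le\theta_{n-1}+15\varepsilon\qquad\text{for all large }n.\tag{18}$$
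Indeed, (18) gives $\limsup\theta_n/n\le0$, and then $\theta_n/n\le\limsup_N\theta_{Nn}/(Nn)\le0$ for every $n$.

Fix $\varepsilon$, and let $\eta$ be given by Lemma 9.

**Step 1: a second-order condition.** Choose polytopes with $\Theta(K,L)\ge\theta_n-\varepsilon/2$. For $0<\eta'\le\eta$ consider the function
$$(x,y)\mapsto\Theta(K-x,L-y)+\eta'\big(a\,\mathcal E(K-x)+b\,\mathcal E(L-y)\big)$$
on $\operatorname{int}K\times\operatorname{int}L$. By Step 0 and (E2), it attains its maximum. The factor multiplying $\eta'$ is bounded above, so for small $\eta'$ the value of $\Theta$ at the maximum point is at least $\theta_n-\varepsilon$. Translate $K$ and $L$ so that this point is $(0,0)$. Put $S=K+L$ and $M=K\cap L$.

Each facet inequality $u\cdot\nu_i\le h_i$ of $M$ is a facet inequality of $K$ or of $L$. Let $\Gamma$ be the union of the facets that come from $L$, and put
$$R=\int_\Gamma u\,\nu^T\,p_M .$$
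Let $M(z)$ be obtained from $M$ by replacing $h_i$ with $h_i-z\cdot\nu_i$ for the facets in $\Gamma$. With $z=y-x$,
$$(K-x)\cap(L-y)\subset M(z)-x .$$

By Prékopa's theorem, $z\mapsto\log\int_{M(z)}e^{\ell\cdot u}du$ is concave, so it lies below its tangent at $z=0$. Hence for every $\ell$,
$$\mathcal E\big((K-x)\cap(L-y)\big)\le\log\int_Me^{\ell\cdot u}du-\ell\cdot x-\frac{\int_\Gamma(z\cdot\nu)e^{\ell\cdot u}}{\int_Me^{\ell\cdot u}du}.$$
Take $\ell=\ell_M+\Sigma_M^{-1}(x+Rz)$ and expand, using that $\mu_M$ is centered. The right side equals
$$\mathcal E(M)+(\text{a linear function of }x,y)-\tfrac12\Sigma_M^{-1}[x+Rz]+o(|x|^2+|y|^2).$$

Now apply (E2) to $K$, $L$ and $S$. Average over $\pm(x,y)$ to remove the linear terms. Maximality at $(0,0)$ then gives, for all $x,y\in\mathbb R^n$,
$$\Sigma_S^{-1}[x+y]+\kappa\,\Sigma_M^{-1}[x+R(y-x)]\le(1+\eta)\big(a\,\Sigma_K^{-1}[x]+b\,\Sigma_L^{-1}[y]\big).\tag{19}$$

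**Step 2: the effect of a section.** Put $g(\xi)=G(|\xi|_K,|\xi|_L,|\xi|_S,|\xi|_M)$. The sections of $K$ and $L$ by $\xi^\perp$ have intersection $M\cap\xi^\perp$, and their sum lies in $S\cap\xi^\perp$. Therefore
$$\theta_{n-1}\ge\theta_n-\varepsilon+g(\xi)-4\max_{N\in\{K,L,S,M\}}|e_N(\xi)|.\tag{20}$$
If $g(\xi)\ge4C_2$ for some $\xi$, then (18) follows from Lemma 8(i). So from now on we assume
$$g(\xi)\le4C_2\qquad\text{for all }\xi\ne0 .\tag{21}$$

We claim that there is $\Lambda=\Lambda(\lambda)$ such that
$$\Lambda^{-1}\Sigma_K\le\Sigma_L,\ \Sigma_S,\ \Sigma_M\le\Lambda\Sigma_K .\tag{22}$$
In (19) take $x=\Sigma_K\xi/|\xi|_K$ and $y=\Sigma_L\xi/|\xi|_L$. Since $\Sigma_S^{-1}[v]\ge(\xi\cdot v)^2/|\xi|_S^2$, we get
$$|\xi|_S\ge\tfrac12(|\xi|_K+|\xi|_L).$$
Taking $x=y$ in (19) gives
$$\Sigma_M\ge\tfrac\kappa2\big(\Sigma_K^{-1}+\Sigma_L^{-1}\big)^{-1}.$$
For an eigenvector $\xi$ of $\Sigma_K^{-1}\Sigma_L$, these two bounds imply the hypotheses of (13). By (21), the eigenvalues of $\Sigma_K^{-1}\Sigma_L$ are then bounded above and below in terms of $\lambda$. The same two bounds now bound $\Sigma_S$ and $\Sigma_M$ below by multiples of $\Sigma_K$, and (21) bounds them above. This proves (22).

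**Step 3: many good directions.** Let $\rho_j$ be the eigenvalues of $R$, and put $r_j=\operatorname{Re}\rho_j$. Corollary 7 says that $\sum r_j(r_j-C_1)\le0$. Every term is at least $-C_1^2/4$, and a term with $r_j\notin[-\eta,C_1+\eta]$ is at least $\eta C_1$. So the number $d$ of indices with $r_j\in[-\eta,C_1+\eta]$ satisfies
$$d\ge\eta n/C_1 .$$

List these $d$ eigenvalues last. Take an orthonormal basis $u_1,\dots,u_n$ of $\mathbb C^n$ in which $R$ is upper triangular with diagonal $\rho_1,\dots,\rho_n$. The spaces $E_j=\operatorname{span}(u_1,\dots,u_j)$ are invariant under $R$. The space $E_{n-d}$ is also invariant under complex conjugation, so its orthogonal complement is the complexification of a real subspace $F$ of dimension $d$.

Extend all quadratic forms to Hermitian forms. Then (19) holds for complex $x,y$. For $N\in\{K,L,S,M\}$ define $\sigma_j(N)>0$ by
$$\sigma_j(N)^{-2}=\min\{\Sigma_N^{-1}[u]:\ u\in u_j+E_{j-1}\}.$$
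These minima are ratios of consecutive leading principal minors of $\Sigma_N^{-1}$. Jacobi's complementary minor identity therefore gives
$$\prod_{j>n-d}\sigma_j(N)^2=\det(\Sigma_N|_F),$$
where $\Sigma_N|_F$ is the restriction of the quadratic form to $F$.

In (19), let $x$ be $s$ times the minimizer for $K$, and $y$ be $t$ times the minimizer for $L$, with $s,t$ real. Modulo $E_{j-1}$,
$$x+y\equiv(s+t)u_j,\qquad x+R(y-x)\equiv\big(s+\rho_j(t-s)\big)u_j .$$
Since $|s+\rho_j(t-s)|\ge|s+r_j(t-s)|$, the numbers $\sigma_j(K),\sigma_j(L),\sigma_j(S),\sigma_j(M)$ satisfy (14) with $\rho=r_j$. Apply Lemma 9 and sum over $j>n-d$:
$$\frac12\log\frac{\det(\Sigma_S|_F)\,\det(\Sigma_M|_F)^{\kappa}}{\det(\Sigma_K|_F)^a\,\det(\Sigma_L|_F)^b}\ \ge\ d(H-\varepsilon).$$

The left side can be computed in any basis of $F$, because $a+b=1+\kappa$. Choose a basis $\xi_1,\dots,\xi_d$ that is orthonormal for $\Sigma_K$ and orthogonal for $\Sigma_L$. Hadamard's inequality for $\Sigma_S$ and $\Sigma_M$ gives
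$$\sum_ig(\xi_i)\ge-\varepsilon d .$$
By (21), at least $\varepsilon d/(4C_2+2\varepsilon)$ of the indices satisfy $g(\xi_i)\ge-2\varepsilon$.

**Step 4: a random combination.** By (22) and the pigeonhole principle, these indices contain a set $\mathcal I$ with $|\mathcal I|\ge c(\varepsilon,\lambda)n$ on which each of the four numbers $\log|\xi_i|_N$ varies by at most $\varepsilon$. Put
$$\xi=|\mathcal I|^{-1/2}\sum_{i\in\mathcal I}Z_i\xi_i ,$$
where the $Z_i$ are independent standard Gaussians.

By (22), the covariance of $\Sigma_N^{1/2}\xi$ has operator norm at most $\Lambda/|\mathcal I|$. Its trace $\mathbb E|\xi|_N^2$ is the average of $|\xi_i|_N^2$ over $\mathcal I$, which is at least $1/\Lambda$. So Lemma 8(ii) applies to all four bodies once $n\ge n_0(\varepsilon,\lambda)$.

Hence some realization of $\xi$ satisfies, for all four $N$ and all $i\in\mathcal I$,
$$|e_N(\xi)|\le\varepsilon,\qquad\big|\log|\xi|_N-\log|\xi_i|_N\big|\le2\varepsilon .$$
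Then $g(\xi)\ge-2\varepsilon-8\varepsilon$, and (20) gives (18). Theorem 4 is proved. ∎

## 7. Proofs of the main results

For $K\in\mathcal K_o^n$ put $r(K)=e^{\mathcal E(K)/n}$. Suppose $r(K)\le r(L)$, and let $\Delta=\log\frac{r(K)}{r(K\cap L)}\ge0$. Theorem 4 reads
$$\log r(K+L)\ge H+\lambda\log\big(r(K)e^{-c_0\Delta}\big)+(1-\lambda)\log\big(r(L)e^{c_0\Delta}\big).$$
By continuity this also holds for $\lambda=\frac12$. The maximum of the right side over $\lambda\in(0,1)$ is attained in $(0,\frac12]$. Taking that maximum gives
$$r(K+L)\ge r(K)e^{-c_0\Delta}+r(L)e^{c_0\Delta}.\tag{23}$$
The right side equals $2\sqrt{r(K)r(L)}\cosh\big(\frac12\log\frac{r(L)}{r(K)}+c_0\Delta\big)$. Since $c_0\le\frac12$, for all $K,L\in\mathcal K_o^n$ we have
$$r\Big(\frac{K+L}2\Big)\ge\sqrt{r(K)r(L)}\,\cosh\Big(c_0\log\frac{\max(r(K),r(L))}{r(K\cap L)}\Big).\tag{24}$$

**Proof of Theorem 1.** Put both centroids at $0$. By (E1), $r(K)=k$, $r(L)=l$, $r(K+L)\le|K+L|^{1/n}$, and $r(K\cap L)\le|K\cap L|^{1/n}\le m\le k$. The right side of (23) is increasing in $\Delta\ge0$. This gives both versions of (3).

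For (4), let $s=\log(k/m)$. If $s\le\log4$, then (3) gives
$$|K+L|^{1/n}-k-l\ge(e^{c_0s}-1)(l-ke^{-c_0s})\ge\frac{c_0}4(e^s-1)\cdot c_0(l-m),$$
which is (4).

If $s>\log4$, use the Cauchy–Schwarz inequality and Plancherel's theorem:
$$\frac{(|K||L|)^2}{|K+L|}\le\|1_K*1_L\|_2^2=\|1_K*1_{-L}\|_2^2\le m^n|K||L| .$$
Hence $|K+L|^{1/n}\ge kl/m\ge k+l+kl/(2m)$, which implies (4). ∎

**Proof of Corollary 2.** Let $K_0=K/k$ and $L_0=L/l$, and write their maximal overlap as $e^{-ns}$. Then $\alpha=\alpha(K,L)=2(1-e^{-ns})\le2ns$. By (3),
$$|K_0+L_0|^{1/n}\ge2\cosh(c_0s)\ge2+\frac{c_0^2\alpha^2}{4n^2}.$$
For $k\le l$, apply the Brunn–Minkowski inequality to $K+L=k(K_0+L_0)+(l-k)L_0$. Since $k\ge(k+l)\frac k{2l}$, this gives (2).

The function $\psi(t)=|(1-t)K_0+tL_0|^{1/n}$ is concave. So $V_1(K_0,L_0)-1=\psi'(0)\ge2(\psi(\frac12)-1)$, which gives the second claim. ∎

**Proof of Theorem 3.** Put the barycenters at $0$. Write $f=e^{-u}$, $g=e^{-v}$, $\bar u=1+\int uf$ and $\bar v=1+\int vg$. Consider the convex sets
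$$K=\{(x,s):s\ge u(x)-\bar u\},\qquad L=\{(x,s):s\ge v(x)-\bar v\}$$
in $\mathbb R^{n+1}$. The measure $e^{-s}1_K$ has mass $e^{\bar u}$ and barycenter $0$. By Jensen's inequality, $\inf_\ell\log\int_Ke^{\ell\cdot(x,s)}=\bar u$.

Let $K_j$ and $L_j$ be the closures of the intersections of $K$ and $L$ with the centered ball of radius $j$. The log-Laplace transforms of $K_j$ are continuous and coercive, and they increase to that of $K$. Hence $\mathcal E(K_j)\to\bar u$. Likewise $\mathcal E(L_j)\to\bar v$.

Using the weight $e^{-s}$ as a competitor in the definition of $\mathcal E$,
$$\mathcal E\Big(\frac{K_j+L_j}2\Big)\le\frac{\bar u+\bar v}2+\log\int h,\qquad\mathcal E(K_j\cap L_j)\le\max(\bar u,\bar v)+\log\int\min(f,g).$$
Insert these bounds in (24), in dimension $n+1$, and let $j\to\infty$. This gives the first inequality in (5). The second follows from $\int\min(f,g)=1-\frac12\|f-g\|_1$.

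Finally, let
$$\psi(t)=\log\int\sup_{(1-t)x+ty=z}f(x)^{1-t}g(y)^t\,dz .$$
This function is concave and $\psi(0)=0$. By [CF, Proposition 3.11 and Lemma 5.4], $\psi'(0)=\delta J(f,g)-n-\int f\log f$. Now (6) follows from $\psi'(0)\ge2\psi(\frac12)$, the first inequality in (5), and the bound $\log\cosh s\ge s^2/4$ on $[0,1]$. ∎

**Remark.** The constant $c_0$ enters only through Lemma 9. If (10) held with $C_1=1$, then $1+\rho(y-1)\ge\min(1,y)$ in (16), and Lemma 9 would hold with $\kappa=1-2\lambda$. The proof of (3) would then give Dar's conjecture (1) exactly. We do not know whether (10) holds with $C_1=1$.
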